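\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\Pac{P_{\mathrm{ac}}}
\newcommand\jp[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Dispersive estimates with attractive long-range potentials]{Sharp Dispersive Estimates for the Schr\"odinger Equation with Attractive Long-Range Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H=-\Delta+V$ on $\R^d$, $d\ge3$, where $V$ is asymptotic to $-Z|x|^{-\mu}$ with $Z>0$ and $0<\mu<2$. We prove that the continuous part of $e^{-itH}$ maps $L^1$ to $L^\infty$ with norm $O(|t|^{-d/2}+|t|^{-1})$. No symmetry, smallness or spectral condition is imposed. In three dimensions Coulomb singularities are allowed, so the result covers an electron in the field of any finite system of fixed nuclei. We also find the leading long-time term in operator norm. It shows that the rate $|t|^{-1}$ is exact for every such potential.
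\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
We study the $L^1\to L^\infty$ decay of $e^{-itH}$ on the continuous subspace of
\[
H=-\Delta+V\quad\text{on }\R^d,
\]
where $V$ behaves like $-Z|x|^{-\mu}$ at infinity, $Z>0$ and $0<\mu<2$.

The free rate $|t|^{-d/2}$ persists for rapidly decaying, sufficiently regular potentials when zero is a regular point of the spectrum; see Journ\'e, Soffer and Sogge \cite{JSS}, Goldberg and Schlag \cite{GS}, and Beceanu and Goldberg \cite{BG}. Their perturbative methods do not reach $\mu<2$. For slowly decaying repulsive potentials, Mizutani \cite{Mi} proved Strichartz estimates. Black, Toprak, Vergara and Zou \cite{BTVZ} proved pointwise decay of radial solutions in the repulsive Coulomb case.

An attractive tail changes the rate. Following work of Yafaev \cite{Yaf}, Fournais and Skibsted \cite{FS} showed that the spectral density does not vanish at zero energy, so that the local decay in weighted $L^2$ spaces is exactly $|t|^{-1}$. Hoshiya and Taira \cite{HT} proved the $L^1\to L^\infty$ bound $|t|^{-1/2}$ in one dimension. They noted that no rate better than $|t|^{-1}$ is possible in higher dimensions. Gao, Jia and Zhang \cite{GJZ} then proved the sharp bound $|t|^{-3/2}+Z|t|^{-1}$ for $-\Delta-Z|x|^{-1}$ on $\R^3$, using Hostler's exact formula for the Green function.

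As far as we know, this exactly solvable operator is the only attractive example with $\mu<2$ in dimension $d\ge2$ for which the estimate has been proved. The obstacle is that attraction focuses waves. Caustics form at all scales, and they might dominate the threshold term. We show that they do not.

\subsection{Main results}

\begin{assumption}\label{A}
Let $d\ge3$, $0<\mu<2$ and $Z>0$. The potential is $V=V_1+W$ with $V_1,W$ real, where $V_1\in C^\infty(\R^d)$ and, for some $\epsilon_0>0$,
\[
|\partial^\alpha(V_1(x)+Z|x|^{-\mu})|\le C_\alpha|x|^{-\mu-\epsilon_0-|\alpha|},\qquad |x|\ge1.
\]
If $d\ge4$, then $W=0$. If $d=3$, then $W$ has compact support, is smooth outside a finite set $\mathcal S$, and satisfies $|\partial^\alpha W(x)|\le C_\alpha\operatorname{dist}(x,\mathcal S)^{-\nu-|\alpha|}$ for some $\nu<3/2$.
\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumption \ref{A}, for all $t\ne0$,
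\[
\|e^{-itH}\Pac(H)\|_{L^1\to L^\infty}\le C\big(|t|^{-d/2}+|t|^{-1}\big).
\]
\end{theorem}

Let $R(\zeta)=(H-\zeta)^{-1}$, and let $\cE(E)=(2\pi i)^{-1}(R(E+i0)-R(E-i0))$, $E\ge0$, be the spectral density.

\begin{theorem}\label{thm:asym}
Under Assumption \ref{A}, $\cE(0)$ is bounded from $L^1$ to $L^\infty$, and there is $\delta>0$ such that
\[
\Big\|e^{-itH}\Pac(H)-\frac{\cE(0)}{it}\Big\|_{L^1\to L^\infty}\le C|t|^{-1-\delta},\qquad|t|\ge1.
\]
Consequently
\[
\lim_{|t|\to\infty}|t|\,\|e^{-itH}\Pac(H)\|_{L^1\to L^\infty}=\sup_x\cE(0;x,x)\in(0,\infty).
\]
\end{theorem}

\begin{remark}
In $\R^3$ the theorems apply to $V=-\sum_jZ_j|x-R_j|^{-1}$, for any finitely many centers and any real charges with $\sum_jZ_j>0$. For one center, scaling recovers the estimate of \cite{GJZ}, and Theorem \ref{thm:asym} adds the asymptotics in norm. In general the non-radial part of $V$ may itself be long-range.
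\end{remark}

\begin{remark}
The rate is independent of $d$ and $\mu$ for a geometric reason. In any plane through the origin, the Jacobi metric of $-Z|x|^{-\mu}$ at nonnegative energy has nonpositive curvature. So two directions never focus, and they give the factor $|t|^{-1}$. The other $d-2$ directions give a further gain. This curvature property is classical for Coulomb potentials \cite{KK}. The zero-energy deflection angle, which we also use, is central in the work of Derezi\'nski and Skibsted \cite{DS}.
\end{remark}

\subsection{Organization of the paper}
Section 2 decomposes the spectral density according to the distance at which a trajectory passes the origin. Section 3 estimates the resulting oscillatory integrals, and then treats high frequencies and short times. Section 4 extracts the threshold term and proves both theorems.

\subsection{Notation}
We write $\jp x=(1+|x|^2)^{1/2}$ and $\hat x=x/|x|$, and $f\sim g$ means $f\lesssim g\lesssim f$. The smooth function $\chi$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Objects attached to $H_1=-\Delta+V_1$ carry the index $1$.

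Trajectories are Hamilton curves of $|\xi|^2+V(z)$. At energy $E$ they project to geodesics of the Jacobi metric $(E-V)dz^2$. We call these geodesics \emph{rays}, and their length the \emph{action}. At a single scale we use the standard semiclassical calculus \cite{Zw}.

\section{The spectral measure}

\subsection{Resolvent estimates}

\begin{proposition}\label{prop:res}
For each $m\ge0$ there is $s_m$ such that, for $\operatorname{Re}\zeta\ge0$ and $0<|\operatorname{Im}\zeta|\le1$,
\[
\|\jp x^{-s_m}\partial_\zeta^mR(\zeta)\jp x^{-s_m}\|\le C_m\jp\zeta^{1-m/2}.
\]
\end{proposition}

\begin{proof}
For $|\zeta|\le1$ this is \cite[Theorem 1.2]{FS}. That theorem requires unique continuation, which holds here. It also requires $V$ to be the sum of a compactly supported, relatively compact potential and a symbol $\widetilde V$ of order $-\mu$ with
\[
-\widetilde V\gtrsim\jp x^{-\mu},\qquad -2\widetilde V-x\cdot\nabla\widetilde V\gtrsim\jp x^{-\mu}.
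\]
We take $\widetilde V=-Z\jp x^{-\mu}+(1-\chi(|x|/R))(V+Z\jp x^{-\mu})$ with $R$ large.

There are no positive eigenvalues, by the Kato--Agmon--Simon theorem. On compact subsets of $(0,\infty)$ the bound therefore follows from Mourre theory \cite{JMP}, with the generator of dilations cut off near $\operatorname{supp}W$. For large $\zeta$ and $W=0$, the standard high-energy bound \cite{Je} is $O(|\zeta|^{-(m+1)/2})$, with any $s_m>m+\frac12$. The case of large $\zeta$ and $W\ne0$ is treated after the next lemma.
\end{proof}

\begin{lemma}\label{lem:had}
Let $d=3$, let $\mathcal B$ be a ball containing $\operatorname{supp}W$, and fix $A>0$. Put $G_k=R_1(k^2+i0)$, and let $\varphi_x(k)$ be the distance from $0$ to $x$ in the metric $(k^2-V_1)dz^2$. For large $k$, $z\in\mathcal B$ and $|x|\le k^A$,
\[
|\partial_k^j(e^{-i\varphi_x(k)}G_k(x,z))|\le C_j|x-z|^{-1}\qquad(j\ge0).
\]
Also $\varphi_x'\sim|x|$, and $|\varphi_x^{(j)}|\lesssim|x|k^{-1-j}$ for $j\ge2$. The operator $(1+G_kW)^{-1}$ and all its $k$-derivatives are bounded on $L^2(\mathcal B)$, uniformly for large $k$.
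\end{lemma}

\begin{proof}
The metric $(1-k^{-2}V_1)dz^2$ is a small long-range perturbation of the Euclidean one. Its exponential map at $z$ is a global diffeomorphism, which differs from a translation by $k^{-2}$ times a symbol of order one depending smoothly on $(z,k^{-2})$. Let $\mathrm d=\mathrm d(x,z)$ be the distance in this metric. We obtain the bounds on $\varphi_x=k\,\mathrm d(x,0)$, and we see that $k\,\mathrm d-\varphi_x$ has bounded $k$-derivatives.

After a conformal conjugation, Hadamard's construction \cite[\S17.4]{Ho} applies globally. It gives the outgoing parametrix
\[
e^{ik\mathrm d}\Big(\frac{\alpha_0}{\mathrm d}+\sum_{j=1}^N\alpha_jk^{1-2j}\pi_{j-1}(k\mathrm d)\Big),
\]
where $\pi_j$ is a polynomial of degree $j$. The transport equations show that $\alpha_j$ is a symbol of order $-j$ in $x$. So the parametrix obeys the asserted bound, and its error is $O(k^{C-N}\jp x^{-3})$. By the high-energy resolvent bound and elliptic regularity, it differs from $G_k(x,z)$ by $O(k^{C-N}\jp x)$. The $k$-derivatives of this difference are bounded by powers of $k\jp x$ that do not depend on $N$. By interpolation they too are small when $N$ is large. This proves the kernel estimate.

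It follows that $\partial_k^jG_kW$ has Hilbert--Schmidt norm $O(\|W\|_2)$ on $L^2(\mathcal B)$. For bounded $W$ the operator norm of $G_kW$ is $O(k^{-1})$. By density it tends to zero for every $W\in L^2(\mathcal B)$, which proves the last claim.
\end{proof}

To finish the proof of Proposition \ref{prop:res}, use
\begin{equation}\label{eq:resid}
R=R_1-R_1W(1+R_1W)^{-1}R_1 .
\end{equation}
Since $W$ maps $L^2(\mathcal B)$ to $H^{-2}$, the operator $\jp x^{-s_m}\partial_\zeta^mR_1W$ is $O(|\zeta|^{(1-m)/2})$. With this bound on the remainder, Taylor's formula extends the estimates of Lemma \ref{lem:had} for $R_1W$ from the real axis to the strip. Thus $\partial_\zeta^j(1+R_1W)^{-1}=O(|\zeta|^{-j/2})$ there, and Leibniz' rule applies.

By the proposition, $\Pac=1_{[0,\infty)}(H)$. For large $j$ and $C$, the operator $(H+C)^{-j}$ maps weighted $L^2$ to weighted $L^\infty$, and $\cE(E)=(E+C)^{2j}(H+C)^{-j}\cE(E)(H+C)^{-j}$. Hence $\cE(E)$ has a continuous, real, symmetric kernel, and
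\begin{equation}\label{eq:ker}
|\partial_E^m\cE(E;x,y)|\le C_m(\jp x\jp y)^{s_m}\jp E^{C_d-m/2},\qquad E\ge0.
\end{equation}
The kernel of $e^{-itH}\Pac$ is the oscillatory integral
\[
K(t;x,y)=\int_0^\infty e^{-itE}\cE(E;x,y)\,dE.
\]

\subsection{Scales and localization}
From here through Section \ref{ss:core} we assume that
\[
|y|\le|x|=X,\qquad X\text{ is large}.
\]
A quantity is \emph{tempered} if it is $O(X^C)$ for some $C$, and \emph{negligible} if it is $O(X^{-j})$ for all $j$. We write $f\lessapprox g$ if $|f|\le C_\epsilon X^\epsilon g$ for all $\epsilon>0$. Fix a small $\kappa>0$, to be chosen in Section \ref{ss:core}.

We divide the tempered energies into the windows $I_0=[0,2X^{-\mu}]$ and $I_j=[2^{j-1},2^{j+1}]X^{-\mu}$, $j\ge1$.
\begin{itemize}
\item A window $I$ is \emph{low} if $\sup I\le8X^{2\kappa}$. Then we put $r_*=X^\kappa$.
\item Otherwise it is \emph{high}, and we put $r_*=1$. High windows are used only when $W=0$.
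\end{itemize}
For $E\in I$ and $r_*\lesssim b\lesssim X$, the momentum, angular momentum and time at scale $b$ are
\[
p(b)=(\sup I+b^{-\mu})^{1/2},\qquad \ell(b)=bp(b),\qquad T(b)=b/p(b).
\]
Put $p_y=p(\jp y)$, $\ell_y=\ell(\jp y)$ and $m_y=\jp y^{-(d-2)/2}\ell_y^{-1/2}$, and likewise for $x$. The normalized energy is $\omega=E/p_x^2$.

With $z=b\tilde z$ and $h=1/\ell(b)\lesssim X^{-c}$, we have $H-E=p(b)^2P_b$, where
\begin{equation}\label{eq:model}
P_b=-h^2\Delta-\gamma|\tilde z|^{-\mu}-\widetilde E+O(X^{-c}),\qquad \widetilde E=E/p(b)^2.
\end{equation}
Here $\gamma=Zb^{-\mu}/p(b)^2$ in a low window and $\gamma=0$ in a high one, so $\gamma+\widetilde E\sim1$. The error is small with all $(\tilde z,\omega)$-derivatives on the region $\jp z\sim b$.

A \emph{function at scale $b$} is a tempered function, supported in $\jp z\sim b$, with compact semiclassical microsupport. It is \emph{forward (backward) escaping} if the trajectories of energy $E$ through its microsupport stay in $\jp z\ge cb$ for all positive (negative) times. On that region
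\[
\tfrac{d^2}{ds^2}|z|^2=8E-8V-4z\cdot\nabla V\gtrsim E+\jp z^{-\mu}.
\]
For the model in \eqref{eq:model}, the sine of the angle between $z$ and $\xi$ is a constant divided by $|z||\xi|$, and $|z||\xi|$ grows like a power of $|z|$. So after a time $O(T(b))$ an escaping trajectory is far away and nearly radial.

In a low window, let $H_b$ be $H$ with $V$ modified smoothly, at scale $b$, inside $|z|\le cb/2$. In a high window let $H_b=H$. We use the symmetric bilinear form $[F,G]=\int F\,\cE(E)G\,dz$.

\begin{lemma}\label{lem:loc}
\textup{(a)} Let $F,G$ be functions at scale $b$. Suppose that at least one of them is forward escaping and at least one is backward escaping. Let $\psi\in C_c^\infty(\R)$ equal $1$ on a large enough interval. Up to a negligible error,
\[
[F,G]=\frac1{2\pi}\int\psi(s/T(b))\,e^{isE}\int F\,e^{-isH_b}G\,dz\,ds.
\]
\textup{(b)} If $F$ at scale $b$ escapes in both directions, then $\cE(E)F$ is pointwise negligible in $\jp z\le c'b$, for some $c'>0$.
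\end{lemma}

\begin{proof}
Let $G\in L^2$ be tempered and supported in $|z|\le Cb$, and put $u=R(E+i0)G$. Let $\mathcal K_r$ be the part of the energy surface where $r\le|z|\le2r$ and $z\cdot\xi\le-\frac12|z||\xi|$. We claim that $u$ is microlocally negligible near $\mathcal K_r$, for tempered $r\ge2Cb$.

Put $\eta=X^{-B}$ and $u_\eta=R(E+\eta+i\eta)G$. By Proposition \ref{prop:res}, $u-u_\eta=O(X^{C'-B})$ on $|z|\le4r$, with $C'$ independent of $B$. The function $u_\eta$ is tempered in $L^2$. By the Combes--Thomas estimate it is negligible outside a ball of tempered radius.

At any scale $r'\ge r$, rescale using the momentum $(E+\eta+r'^{-\mu})^{1/2}$. The equation for $u_\eta$ becomes semiclassical, with uniformly smooth symbol, $h\lesssim X^{-c}$, and imaginary part of the favorable sign. Backward trajectories from a small neighborhood of $\mathcal K_{r'}$ enter the interior of $\mathcal K_{4r'}$. Let $A_{r'}$ be a microlocal cutoff to such a neighborhood. The elliptic and propagation estimates \cite[Appendix E]{DZ} give
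\[
\|A_{r'}u_\eta\|\le C\|A_{4r'}u_\eta\|+O(X^{-\infty}).
\]
Iterating $O(\log X)$ times costs only a power of $X$, so $A_ru_\eta$ is negligible. Since $B$ is arbitrary, the claim follows.

Now let $F$ be forward escaping, and write $T=T(b)$ and $F_s=e^{-is(H_b-E)}F$. Integration by parts in $s$ gives, up to a negligible error,
\[
\int Fu=i\int_0^\infty\psi(s/T)\int F_sG\,dz\,ds-\int F'u,\qquad F'=\frac1T\int_0^\infty\psi'(s/T)F_s\,ds.
\]
The function $F'$ is microlocalized at distant outgoing points of the energy surface. Its conjugate is therefore microlocalized on sets $\mathcal K_r$, and $\int F'u$ is negligible.

The resolvent kernel is symmetric, so the same formula holds if $G$ is forward escaping instead. Complex conjugation gives the formula for $R(E-i0)$ when $F$ or $G$ is backward escaping. Subtracting proves (a).

For (b), take any $G$ supported in $\jp z\le2c'b$. On that set $\int\psi(s/T)F_s\,ds$ is negligible, so $\cE(E)F$ is negligible there in $L^2$. Elliptic regularity gives the pointwise bound.
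\end{proof}

\subsection{Waves issued from a point}
Write $F\equiv G$ if $\int(F-G)u$ is negligible for every solution of $(H-E)u=0$ that is tempered on balls of tempered radius. Suppose $\jp y\ge r_*$, and define
\[
f_y(z)=\chi\Big(\frac{4|z-y|}{\jp y}\Big)\frac1{(2\pi)^d}\int e^{i(z-y)\cdot\xi}\theta(\xi/p_y)\,d\xi.
\]
Here $\theta$ is real and radial. It equals $1$ near the annulus $\{p_y^2|\xi|^2+V(y)\in I\}$ and is supported close to it. By microlocal ellipticity, $\delta_y\equiv f_y$.

Split $\theta$ according to direction, so that
\[
f_y=f_y^-+f_y^0+f_y^+,\qquad f_y^+=\overline{f_y^-}.
\]
The part $f_y^\pm$ has directions within a small angle $\vartheta$ of $\pm\hat y$. The part $f_y^0$ has directions at angle at least $\vartheta/2$ from both. Then $f_y^+$ is forward escaping and $f_y^-$ is backward escaping. By its angular momentum, $f_y^0$ escapes in both directions.

A \emph{wave from $y$ at scale $b$} is a function at scale $b$ of the form
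\begin{equation}\label{eq:wave}
m_y\,\ell(b)^{d/2}\,b^{-1-d/2}\,a(z/b,\omega)\,e^{iS_y(z)},\qquad\partial^\alpha a\lessapprox1,
\end{equation}
where $S_y$ is the action along a smooth family of rays from $y$.

Let $f$ be one of the parts of $f_y$, and let $b=\jp y$. Let $\tilde f$ be a smooth average of $e^{-is(H_b-E)}f$ over $s_0<s/T(b)<2s_0$, with $s_0$ small and fixed. Then $\tilde f\equiv f$. By the short-time parametrix and stationary phase in $s$, the function $\tilde f$ is a WKB state with phase $S_y$ and amplitude $O(\ell_y^{(d-1)/2}b^{-d})$. Thus it is a wave from $y$ at scale $\jp y$.

The next lemma carries the incoming wave inward. Each part of it is stopped near its closest approach to the origin.

\begin{lemma}\label{lem:transport}
Let $M$ be large, and let $\vartheta$ be small depending on $M$. If $r_*\le r\le|y|/M$, then
\[
f_y^-\equiv F_{y,r}^{\mathrm{bot}}+\sum_{b\ \mathrm{dyadic},\ r\lesssim b\lesssim|y|/M}F_{y,b}.
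\]
The terms are backward escaping waves from $y$, at scales $r$ and $b$. The $F_{y,b}$ are also forward escaping. At each of these scales $b$ the following hold.
\begin{enumerate}
\item[(i)] The function $(S_y(z)-S_y(b\hat y))/\ell(b)$ is bounded in $C^\infty$ in $(\tilde z,\omega)$ on a fixed neighborhood of the support. It is within $O(X^{-c})$ of the corresponding function for the potential $-Z|z|^{-\mu}$.
\item[(ii)] $S_y(b\hat y)=\int_b^{|y|}(E+Zr'^{-\mu})^{1/2}dr'+O(X^{-c}\ell_y)$, with all $\omega$-derivatives.
\end{enumerate}
The escape constants and the bounds in \textup{(i)} are independent of $M$ and $\vartheta$. The lemma also holds with $x$ in place of $y$.
\end{lemma}

\begin{proof}
\emph{Step 1: rays.} Put $\tau=\log|z|$ and $\tau_1=\log|y|$, and let $w$ be normal coordinates for $\hat z$ centered at $\hat y$. The wave $\tilde f_y^-$ is supported where $|w|\lesssim\vartheta$ and $|y|/2\le|z|\le(1-2c_0)|y|$, with $c_0>0$ fixed. For a small fixed $\sigma$ we work in the cone
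\[
\Gamma=\{r/2\le|z|\le(1-c_0)|y|,\ |w|\le2\sigma\}.
\]
The Jacobi metric is $\rho^2(d\tau^2+d\hat z^2)$, where
\[
\rho=|z|(E-V)^{1/2}=\rho_0(\tau)e^q,\qquad\rho_0=|z|(E+Z|z|^{-\mu})^{1/2}.
\]
The function $g=\partial_\tau\log\rho_0$ takes values in $[1-\mu/2,1]$ and has bounded $(\tau,\omega)$-derivatives. The function $q$ is $O(X^{-c})$ with all derivatives. Since $\tau$ ranges over an interval of length $O(\log X)$, integrating such an error only decreases $c$.

A ray written as a graph over $\tau$, with angular velocity $v$, satisfies
\[
\nabla_\tau v=(1+|v|^2)(\nabla_{\hat z}\log\rho-v\,\partial_\tau\log\rho).
\]
In coordinates this reads
\begin{equation}\label{eq:ray}
w''+g(\tau)w'=Q(\tau,w,w',\omega)+O(X^{-c}),
\end{equation}
where $Q$ has bounded derivatives and vanishes to second order at $w'=0$. Solve \eqref{eq:ray} for $\tau\ge\tau_0$, with data $(w_0,v_0)=O(\sigma)$. Gronwall's inequality gives $|w'|\lesssim|v_0|e^{-c(\tau-\tau_0)}+X^{-c}$. For derivatives in $(\tau_0,w_0,v_0,\omega)$ we obtain by induction
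\begin{equation}\label{eq:der}
|\partial^\alpha w|\lesssim1,\qquad|\partial^\alpha w'|\lesssim e^{-c(\tau-\tau_0)}+X^{-c}.
\end{equation}
Indeed, in the equation for $\partial^\alpha w$, every term other than $\partial^\alpha w''+g\,\partial^\alpha w'$ contains a factor $O(X^{-c})$ or a lower derivative of $w'$.

Put $J(\tau)=\int_\tau^{\tau_1}\rho_0^{-1}d\tau'$, so that $\rho_0J\sim1$ on $\Gamma$. Up to errors $O(|v_0|+X^{-c})$, the linearized equation gives
\[
\partial w(\tau_1)/\partial w_0=1,\qquad\partial w(\tau_1)/\partial v_0=(\rho_0J)(\tau_0).
\]
So the condition $w(\tau_1)=0$ has a unique small solution $v_0=v(\tau_0,w_0,\omega)$. It has bounded derivatives of all orders, and
\begin{equation}\label{eq:v}
v=-\frac{w}{\rho_0J}+O(|w|^2+X^{-c}),\qquad\partial_wv=-\frac1{\rho_0J}+O(|w|+X^{-c}).
\end{equation}
Thus $\Gamma$ is foliated by rays from $y$, and along them $|w|$ decays exponentially in $\tau$, up to $O(X^{-c})$. The gradient of the action on the cylinder is $-\rho(1,v)(1+|v|^2)^{-1/2}$. This gives (i). Integrating along the axis $w=0$ gives (ii).

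\emph{Step 2: amplitudes.} Conjugation by $|z|^{(d-2)/2}$ turns $|z|^2(H-E)$ into
\[
-\partial_\tau^2-\Delta_{\hat z}+(d-2)^2/4-\rho^2.
\]
The homogeneous transport equation says that $a_0^2|\partial_\tau S_y|\,d\hat z$ is invariant along rays. By \eqref{eq:v} and $J'=-1/\rho_0$, the Jacobian of the map along rays from level $\tau$ to the top of $\Gamma$ is comparable to $(\rho/\ell_y)^{d-1}$. If $a_0=1$ at the top, it follows that
\[
a_0\sim(\rho/\ell_y)^{(d-2)/2}.
\]
By \eqref{eq:der}, the derivatives of $\log a_0$ are $O(\log X)$.

We solve $(H-E)u=\tilde f_y^-$ in $\Gamma$ by a WKB series that vanishes at the top. The conjugated source $|z|^{(d+2)/2}\tilde f_y^-$ has amplitude $O(m_y\ell_y^{d/2})$. So the leading amplitude is $\lessapprox m_y\rho^{(d-2)/2}$, with all derivatives. Each further transport equation gains a factor $\rho^{-1}\lesssim X^{-c}$, up to logarithms. The error can therefore be made negligible.

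\emph{Step 3: cutoffs.} Let $\chi_\Gamma=\chi(2|w|/\sigma)(1-\chi(|z|/r))$. Then $\tilde f_y^-\equiv-[H,\chi_\Gamma]u$. Call the part near $|z|\sim r$ the bottom piece, and split the rest dyadically in $|z|$. The commutator costs a factor $\rho$, so all pieces have the form \eqref{eq:wave}.

All pieces are incoming, and hence backward escaping. The lateral pieces lie in $\sigma/2\le|w|\le\sigma$. By \eqref{eq:v} their angular momentum is $\gtrsim\sigma\ell(b)$, so they are also forward escaping. Finally, rays through $\operatorname{supp}\tilde f_y^-$ satisfy $|w|\le C(M)\vartheta$ as long as $|z|\ge|y|/M$. For small $\vartheta$ there are thus no lateral pieces at those scales.
\end{proof}

\section{Dispersive estimates for the Schr\"odinger propagator}

\subsection{Reduction to four types of terms}
The central estimate concerns the truncated kernel
\[
K_\Omega(t;x,y)=\int_0^\infty e^{-itE}\chi(E/\Omega)\cE(E;x,y)\,dE.
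\]

\begin{proposition}\label{prop:main}
Fix $A>0$ and put $\delta_0=\min(\mu,1)/5$. Let $|y|\le|x|=X$ with $X$ large, and let $1\le t\le X^A$. Suppose that either $\Omega=X^{2\kappa}$, or $W=0$ and $1\le\Omega\le(2t)^A$. Then
\[
|K_\Omega(t;x,y)|\lesssim t^{-1}X^{-\delta_0}+t^{-5/4},\qquad|\cE(0;x,y)|\lesssim X^{-\delta_0}.
\]
\end{proposition}

Write $\chi(E/\Omega)$ as a sum of $O(\log X)$ cutoffs $\chi_I$ adapted to the windows. We shall choose constants in the following order: a small $\beta_0$, a large $M$, the angle $\vartheta$, a large $M'\ge M$, and finally the support of $\theta$. We discard negligible errors throughout.

If $I$ is low and $|y|\le Mr_*$, write $\cE(E;x,y)=[f_x,\delta_y]$. Apply Lemma \ref{lem:transport} with $r=r_*$ to $f_x^-$, and its conjugate to $f_x^+$.

In all other cases write $\cE(E;x,y)=[f_x,f_y]$. If $I$ is high and $|y|\le Mr_*$, we put $f_y^0=f_y$ and $f_y^\pm=0$. This is allowed, since in a high window every function at scale $1$ escapes in both directions. In $[f_x^-,f_y^-]$, transport both factors down to $r=r_*$. The term $[f_x^+,f_y^+]$ is its conjugate.

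If $X\le M'\jp y$, we leave the remaining terms as they are. If $X>M'\jp y$, then $[f_x^0,f_y]$ is negligible by Lemma \ref{lem:loc}(b). What remains is $[f_x^-,\tilde f_y^0+\tilde f_y^+]$ and its conjugate, and there we transport $f_x^-$ down to $r=\jp y$.

By Lemma \ref{lem:loc}(b), a lateral piece does not interact with anything at a much smaller scale. We are left with $O(\log X)$ terms of the following types, and their conjugates.
\begin{enumerate}
\item[I.] $[f_x^i,f_y^j]$, where $X\le M'\jp y$ and $(i,j)\ne(-,-),(+,+)$.
\item[II.] $[F_x,F_y]$, where both are waves at scale $b=\jp y<X/M'$, $F_x$ is backward escaping and $F_y$ is forward escaping.
\item[III.] $[F_x,F_y]$, where both are waves from Lemma \ref{lem:transport} at a common scale $b\lesssim|y|/M$, escaping in both directions.
\item[IV.] $[F_x,G]$ in a low window, where $F_x$ is a wave at scale $O(r_*)$. Here $G$ is a wave from $y$ at scale $O(r_*)$, or $G=\delta_y$ with $|y|\lesssim r_*$.
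\end{enumerate}
Lemma \ref{lem:loc}(a) applies to types I, II and III.

\subsection{Oscillatory integrals and classical geometry}

\begin{lemma}\label{lem:osc}
Let $\mathcal Q$ be a fixed box in the variables $(\omega,w)\in\R^{1+n}$, and let $a\in C_c^\infty(\mathcal Q)$ satisfy $\partial^\alpha a\lessapprox1$. Let $\Phi$ be real, with $|\partial^\alpha\Phi|\le C_\alpha X^C$ for $|\alpha|\ge2$. For tempered $\Lambda_0\ge1$ and $\Lambda>0$ put
\[
D=\operatorname{diag}(\Lambda_0,\Lambda,\dots,\Lambda)^{-1/2},\qquad\mathcal N=D\Phi''D.
\]
Suppose that $\mathcal N$ is bounded on $\mathcal Q$. Suppose also that $\Sigma\mathcal N\mathbf e\cdot\mathbf e\ge c|\mathbf e|^2$ on $\mathcal Q$, for a constant orthogonal matrix $\Sigma=\operatorname{diag}(-1,\Sigma')$. Then
\[
\int_{\omega\ge0}a\,e^{i\Phi}\,d\omega\,dw\lessapprox\Lambda_0^{-1/2}\Lambda^{-n/2}.
\]
\end{lemma}

\begin{proof}
If $\Lambda<1$, we freeze $w$ and use the case $n=0$. So let $\Lambda\ge1$. Interpolating between the bound on $\mathcal N$ and the bounds on high derivatives gives $\partial^\alpha\mathcal N\lessapprox1$.

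Take a smooth partition into boxes with sides given by $D$, and rescale each to unit size. On each box the phase is a linear function plus a function whose derivatives are $\lessapprox1$. A box that does not meet $\omega=0$ is therefore negligible unless $|D\nabla\Phi|\le X^\epsilon$ at its center. A box that meets $\omega=0$ is negligible unless the $w$-components of $D\nabla\Phi$ obey this bound.

In the rescaled variables $\Sigma D\nabla\Phi$ is a strongly monotone map. So is its $w$-part on $\omega=0$. Hence only $O(X^{(n+1)\epsilon})$ boxes remain, each of volume $\Lambda_0^{-1/2}\Lambda^{-n/2}$.
\end{proof}

Consider now the model $|\xi|^2-\gamma|z|^{-\mu}=\widetilde E$, with $\gamma>0$ and $\widetilde E\ge0$. Let $\mathcal L_y$ be the Lagrangian of trajectories issuing from $y$, and $\mathcal L_x$ that of trajectories arriving at $x$. For a point at infinity we mean a limit of such Lagrangians, as the point recedes in the direction $\hat y$ or $\hat x$ and the parameters converge. Only pieces of trajectories that avoid the origin are considered.

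\begin{lemma}\label{lem:geo}
\textup{(a)} For $s\ne0$, the matrix $\partial z(s)/\partial\xi(0)$ has rank at least $2$.

\textup{(b)} Let $x$ be at infinity. Along a common trajectory the tangent spaces of $\mathcal L_x$ and $\mathcal L_y$ are distinct, except possibly when $y$ is at infinity, $\widetilde E=0$ and $\mu\ge1$.
\end{lemma}

\begin{proof}
The trajectory lies in a plane $\Pi$ through the origin. The Jacobi metric on $\Pi\setminus\{0\}$ has curvature
\begin{equation}\label{eq:curv}
-\frac{\mu^2\gamma\widetilde E\,|z|^{-\mu-2}}{2(\widetilde E+\gamma|z|^{-\mu})^3}\le0.
\end{equation}

(a) By \eqref{eq:curv}, the ray is a nondegenerate local minimum of the action among curves in $\Pi$ with the same endpoints. It persists for nearby energies, with action $S(\widetilde E)$ and travel time $S'(\widetilde E)$. Comparison with the fixed curve gives
\[
S''\le-\tfrac14\int(\widetilde E+\gamma|z|^{-\mu})^{-3/2}|dz|<0.
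\]
So a variation in $\Pi$ that fixes the endpoints and the time also fixes the energy. It is then trivial. Thus $\partial z(s)/\partial\xi(0)$ is invertible on $\Pi$.

(b) The part of $T\mathcal L_y$ tangent to $T^*\Pi$ is spanned by the flow direction and a normal Jacobi field $j$. By \eqref{eq:curv}, $|j|$ is convex in arclength. If $y$ is finite, $|j|$ is strictly increasing after $y$. If $y$ is at infinity, passing to the limit shows that $|j|$ is nondecreasing. In the same way, the field belonging to $\mathcal L_x$ has nonincreasing length.

Suppose that the tangent spaces coincide. Then $|j|$ is constant. Hence $y$ is at infinity and the curvature vanishes, so $\widetilde E=0$. The metric is now a flat cone. The ray has angular momentum $L\ne0$, and it sweeps the angle $\Theta=2\pi/(2-\mu)$ from $\hat y$ to $\hat x$.

Choose unit vectors $a\perp\hat y$ and $a'\perp\hat x$ in $\Pi$, and a unit vector $\mathbf e\perp\Pi$. Rotations in the $(a,\mathbf e)$-plane preserve $\mathcal L_y$, and rotations in the $(a',\mathbf e)$-plane preserve $\mathcal L_x$. Their generators then lie in one Lagrangian subspace, so their symplectic product vanishes. This product is the Poisson bracket of the two angular momenta, namely $\pm|L|\sin\Theta$. It is nonzero when $\mu<1$, because then $\pi<\Theta<2\pi$.
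\end{proof}

\subsection{Terms of type I}
Put $p=p_x\sim p_y$ and $T=T(X)$. By Lemma \ref{lem:loc}(a), the contribution to $K_\Omega$ is
\[
\frac1{2\pi}\int\widehat\chi_I(t-s)\psi(s/T)\mathcal I(s)\,ds,\qquad\mathcal I(s)=\int f_x^i\,e^{-isH_X}f_y^j\,dz,
\]
where $\widehat\chi_I(s)=\int_0^\infty e^{-isE}\chi_I(E)\,dE$. We have $|\widehat\chi_I(s)|\lesssim p^2\jp{p^2s}^{-1}$, and the decay is rapid if $I\ne I_0$.

For small $|s|/T$, the short-time parametrix gives
\begin{equation}\label{eq:short}
|\mathcal I(s)|\lesssim p^d\jp{p^2s}^{-d/2},\quad\text{with rapid decay in $p^2s$ unless }|x-y|\sim p|s|.
\end{equation}
For $|s|\sim T$, $\mathcal I(s)$ is the kernel of a semiclassical Fourier integral operator. It is $O(p^d\ell_x^{-n/2})$ if $\partial z(s)/\partial\xi(0)$ has rank at least $n$.

Suppose that $\gamma$ in \eqref{eq:model} is small enough. Then $I\ne I_0$, the flow is nearly free, and \eqref{eq:short} holds for all $|s|\lesssim T$. Boundedly many windows have $|x-y|\sim pt$, and each of them contributes $O(t^{-d/2})$. The others contribute $O(p^d\jp{p^2t}^{-d})$. The sum is $O(t^{-d/2})$.

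Otherwise $p\lesssim X^{-\mu/2}$. By Lemma \ref{lem:geo}(a) the rank is at least $2$. This is an open condition, so it holds on the microsupports if $X$ is large and $\theta$ is supported close enough to its annulus. Thus $|\mathcal I(s)|\lesssim p^d\jp{p^2s}^{-1}$, and the contribution to $K_\Omega$ is
\[
\lessapprox t^{-1}p^{d-2}\lesssim t^{-1}X^{-\mu/2}.
\]
The contribution to $\cE(0;x,y)$ is at most $\int|\psi(s/T)\mathcal I(s)|\,ds\lessapprox X^{-\mu/2}$.

\subsection{Terms of types II and III}
Put $\ell=\ell(b)$ and $\Lambda_*=\ell^2/\ell_y$. Let $S_*(\omega)$ be the sum of the axial actions, as in Lemma \ref{lem:transport}(ii), of the transported waves in the term. By that formula,
\begin{equation}\label{eq:S}
S_*'\sim\ell_x,\qquad-S_*''\sim\ell_x,\qquad|S_*^{(j)}|\lesssim\ell_x\quad(j\ge1).
\end{equation}

\begin{lemma}\label{lem:normal}
After a finite partition of unity, each term of type \textup{II} or \textup{III} is an integral, over a bounded set of parameters, of expressions
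\[
m_xm_y\ell^{d-1}e^{iS_*}\int_{\R^n}a(w,\omega)e^{i\ell\phi(w,\omega)}\,dw.
\]
Here $\partial^\alpha a\lessapprox1$, and $\phi$ is bounded in $C^\infty$. The first two $\omega$-derivatives of $\ell\phi$ are as small as we wish compared with $\ell_x$. The phase $\Phi=-tp_x^2\omega+S_*+\ell\phi$ satisfies the hypotheses of Lemma \ref{lem:osc}, with $\Lambda_0=\ell_x$ and $\Lambda\gtrsim\Lambda_*$. Moreover, one of the following holds:
\begin{enumerate}
\item[(A)] $n=d-1$ and $p_y\sim p_x$;
\item[(B)] $n=1$ and $\ell^2\lesssim\jp y\,b^{1-\mu}$;
\item[(C)] $n=0$ and $\ell^2\lesssim\jp y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:loc}(a) and \eqref{eq:wave}, the term is an integral over bounded $s$ of
\begin{equation}\label{eq:pair}
m_xm_y\ell^{d-1}e^{iS_*}\int\widetilde F_x\,e^{-isP_b/h}\widetilde F_y\,d\tilde z.
\end{equation}
Here $\widetilde F_x,\widetilde F_y$ are WKB states with amplitudes $\lessapprox1$ and phases bounded in $C^\infty$. The phase bounds do not depend on $M$ for type III, and do not depend on $M'$ for type II. Taking these constants large makes $\ell/\ell_x$ as small as needed. Put $\beta=b^{-\mu}/\sup I$.

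\emph{Step 1: type III with $\beta\le\beta_0$.} Here $E\sim p(b)^2\sim p_y^2\sim p_x^2$. We write $o(1)$ for quantities that can be made small by taking $\beta_0$, $1/M$ and $1/X$ small.

Rays turn through an angle $O(\beta)$, and $b/|y|=o(1)$. Hence $\nabla S_y=-\sqrt E(\hat y+o(1))$, and likewise for $x$. By interpolation, the rescaled phases are close to linear functions in $C^\infty$. So no caustics form for bounded $s$, and the propagated state is a WKB state with phase $S_y$ continued along its rays. The total phase in \eqref{eq:pair} is $\Psi=S_x+S_y$. The integral is negligible unless $\hat x+\hat y=o(1)$, which we now assume.

Write $z=z_1\hat y+w$ with $w\perp\hat y$. We claim that, near the support of the amplitude,
\begin{equation}\label{eq:lens}
E^{-1/2}\nabla_w^2\Psi=\Big(\frac1X+\frac1{|y|}\Big)\mathrm{Id}-\frac1{2E}\int_\R\nabla_w^2V(\lambda\hat y+w)\,d\lambda+o\Big(\frac1{|y|}+\frac\beta b\Big).
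\end{equation}

The ray from $z$ to $y$ is a graph $w(\lambda)$ of slope $o(1)$ over the axial distance $\lambda\in[0,\lambda_1]$, where $\lambda_1=|y|(1+o(1))$. Its points satisfy $\jp{z'}\gtrsim b+\lambda$. Its action is $\sqrt E\int\mathfrak n(1+|w'|^2)^{1/2}d\lambda$, with $\mathfrak n=(1-V/E)^{1/2}$. The second variation of this integral is
\[
\int_0^{\lambda_1}\big(\mathsf A j'\cdot j'+2\mathsf B j\cdot j'+\mathsf C j\cdot j\big)\,d\lambda,
\]
where $\mathsf A=\mathrm{Id}+o(1)$, $\mathsf C=(1+o(1))\nabla_w^2\mathfrak n$, and
\[
|\mathsf B|+(b+\lambda)|\mathsf C|\lesssim\beta b^\mu(b+\lambda)^{-1-\mu}.
\]
Let $j(0)=\mathbf e$ be a unit vector, $j(\lambda_1)=0$ and $q=\|j'\|_{L^2}$. Then $|j(\lambda)-\mathbf e|\le q\lambda^{1/2}$. Dropping the $\mathsf B$-term and replacing $j$ by $\mathbf e$ in the $\mathsf C$-term costs $O(\beta qb^{-1/2}+\beta q^2)$. So the form equals
\[
(1+o(1))q^2+\Big(\int\mathsf C\,d\lambda\Big)\mathbf e\cdot\mathbf e+O(\beta^{3/2}/b).
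\]
The same estimate shows that the form is positive on fields vanishing at both ends. Hence $E^{-1/2}\nabla_w^2S_y\,\mathbf e\cdot\mathbf e$ is its minimum over $j$. The minimum of $q^2$ is $1/\lambda_1$. After rescaling by $b$, dominated convergence replaces the ray in $\int\mathsf C$ by the axial half-line, with error $o(\beta/b)$. Adding the same formula for $S_x$ proves \eqref{eq:lens}.

We freeze $s$ and $z_1$, and use $w/b$ as the variable. Note that $\Lambda_*\sim\sqrt E\,b^2/|y|$. There are three cases.

If $\beta/b\le c_1/|y|$ with $c_1$ small, then \eqref{eq:lens} is comparable to $|y|^{-1}\mathrm{Id}$. We take $n=d-1$ and $\Lambda=\Lambda_*$, which is case (A).

Otherwise $\ell^2\sim Eb^2\lesssim|y|b^{1-\mu}$. If $b$ is below a large constant, we are in case (C).

If $b$ is above that constant, then $|w|\sim b$, and in \eqref{eq:lens} we may replace $V$ by $-Z|z|^{-\mu}$ with an error that is a small multiple of $\beta/b$. For this potential,
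\[
-\int_\R\nabla_wV(\lambda\hat y+w)\,d\lambda=-c_\mu Z\,w|w|^{-1-\mu},\qquad c_\mu>0.
\]
The derivative of this field has the positive eigenvalue $\mu c_\mu Z|w|^{-1-\mu}$ in the direction of $w$. So both main terms of \eqref{eq:lens} are positive in that direction. On a small box we keep only this one variable and take $\Lambda=\ell\beta\gtrsim\Lambda_*$. This is case (B).

In each case $\Phi_{\omega\omega}\sim-\ell_x$. When $n\ge1$ we also have $\Phi_{ww}\sim\Lambda$ and $|\Phi_{\omega w}|\lesssim\ell\lesssim(\ell_x\Lambda)^{1/2}$. Lemma \ref{lem:osc} applies with $\Sigma'=\mathrm{Id}$, because the mixed terms cancel in $\Sigma\mathcal N\mathbf e\cdot\mathbf e$.

\emph{Step 2: the remaining terms.} We argue by compactness. After a rotation, the rescaled potentials and phases form a precompact family in $C^\infty$. Let $X\to\infty$, together with $M\to\infty$ for type III and $M'\to\infty$ for type II. By \eqref{eq:model} and Lemma \ref{lem:transport}(i), every limit is a model configuration with $x$ at infinity. For type III, $y$ is at infinity and $\gamma\gtrsim\beta_0$. For type II, $y$ is finite. It suffices to prove the lemma near each limit configuration, after a microlocal partition of unity.

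The factors in \eqref{eq:pair} are Lagrangian states that depend smoothly on $\omega$. The pairing is negligible away from the intersection of $\mathcal L_x$ and $\mathcal L_y$. Near an intersection point, view it as an inner product and apply the unitary operator $e^{i\lambda h\Delta}$ to both factors. For all but finitely many $\lambda$, this makes both Lagrangians graphs over $\tilde z$. The pairing becomes $\int_{\R^d}a\,e^{i\phi/h}d\tilde z$, and in the limit configuration
\[
\operatorname{rank}\nabla^2\phi=d-\dim(T\mathcal L_x\cap T\mathcal L_y).
\]

If $\gamma=0$ in the limit, we are pairing a free plane wave with a free spherical wave. The rank is $d-1$ and $p_y\sim p_x$, which is case (A).

If $\gamma>0$, then $\ell^2\lesssim b^{2-\mu}\lesssim\jp y\,b^{1-\mu}$. For $\mu<1$, Lemma \ref{lem:geo}(b) gives rank at least $1$, which is case (B). For $\mu\ge1$ we are in case (C).

Choose $n$ linear variables $w$ in which the limiting Hessian $\mathcal N_0$ is invertible, and freeze the others. Take $\Lambda=\ell\gtrsim\Lambda_*$ and $\Sigma'=\operatorname{sgn}\mathcal N_0$. The mixed entries of $\mathcal N$ are $O((\ell/\ell_x)^{1/2})$. So the hypotheses of Lemma \ref{lem:osc} hold near the limit configuration. A finite cover finishes the proof.
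\end{proof}

We now integrate over the energy, with $dE=p_x^2\,d\omega$.

Consider first a conjugate term, or a term for which $tp_x^2$ is much larger or much smaller than $\ell_x$. By \eqref{eq:S}, the $\omega$-derivative of the phase has size $\gtrsim tp_x^2+\ell_x$. Repeated integration by parts leaves only the boundary terms at $E=0$, which occur for $I=I_0$. They are $\lessapprox t^{-1}m_xm_y\ell^{d-1}$. In that window
\begin{equation}\label{eq:zero}
m_xm_y\ell^{d-1}\lesssim(p_xp_y)^{(d-2)/2}\lesssim X^{-\mu/4}.
\end{equation}
The same inequality bounds the contribution to $\cE(0;x,y)$, up to $X^\epsilon$.

In the remaining case $t\sim X/p_x$. By the hypothesis on $\Omega$, this implies $X\lesssim t^C$. Lemmas \ref{lem:osc} and \ref{lem:normal} show that the contribution is
\[
\lessapprox p_x^2m_xm_y\ell^{d-1}\ell_x^{-1/2}\Lambda_*^{-n/2}\sim\frac1t\Big(\frac{\ell^2}{X\jp y}\Big)^{(d-2)/2}\Lambda_*^{(1-n)/2}.
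\]
\begin{itemize}
\item In case (A) this is $t^{-1}(p_y/X)^{(d-2)/2}\sim t^{-d/2}$. The loss $X^\epsilon$ is absorbed in $t^{-5/4}$.
\item In case (B) it is $O(t^{-1}X^{-\min(\mu,1)/2})$.
\item In case (C) we have $\Lambda_*\lesssim\ell\lesssim X^{1/2}$, so it is $O(t^{-1}X^{-1/4})$.
\end{itemize}

\subsection{Terms of type IV}\label{ss:core}
These terms contain all the dependence on the potential in the core. Since $E\lesssim r_*^2$, \eqref{eq:ker} and Lemma \ref{lem:transport} give
\[
[F_x,G]=m_xe^{iS_*(\omega)}B(\omega),\qquad|B|+|B'|\lesssim r_*^{C_0}.
\]
Here $S_*$ satisfies \eqref{eq:S}, and $C_0$ does not depend on $\kappa$. We fix $\kappa\le1/2$ with $C_0\kappa\le1/4$.

Apply van der Corput's lemma. Use the second derivative if $tp_x^2\lesssim\ell_x$, and the first derivative otherwise. In both cases the contribution to $K_\Omega$ is
\[
\lesssim r_*^{C_0}t^{-1}X^{-(d-2)/2}\le t^{-1}X^{-1/4}.
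\]
The contribution to $\cE(0;x,y)$ is $O(X^{-1/4})$. Summing over all terms and windows proves Proposition \ref{prop:main}.

\subsection{High-frequency contribution}

\begin{proposition}\label{prop:far}
Fix $A>0$. If $X=\max(|x|,|y|)$ is large and $1\le t\le X^A$, then
\[
|K(t;x,y)|\lesssim t^{-1}X^{-\delta_0}+t^{-5/4}.
\]
\end{proposition}

\begin{proof}
By symmetry we may assume $X=|x|$.

\emph{The case $W=0$.} Write
\[
e^{-itH}e^{iz\cdot\xi}=e^{iz\cdot\xi-it|\xi|^2}a(t,z-2t\xi,\xi).
\]
Then $i\partial_sa=(-\Delta+V(z+2s\xi))a$ and $a(0)=1$. Let $a_0=\exp(-i\int_0^sV(z+2s'\xi)\,ds')$. Derivatives of $V$ have uniformly bounded integrals along lines. So for $s\le t$, $|\xi|\ge1$ and $|\alpha|\ge1$,
\[
\partial_{z,\xi}^\alpha a_0=O(t^{|\alpha|}/|\xi|).
\]

The propagator of the equation for $a$ is bounded on $C_b^\infty$, with a finite loss of derivatives and polynomial growth in $t$, uniformly in $\xi$. To see this, commute with $z-z_0$ and $\nabla$ to bound weighted Sobolev norms, and sum over unit cubes. The difference $a-a_0$ solves the equation with source $\Delta a_0$. Hence $\partial_{z,\xi}^\alpha(a-a_0)=O(t^{C_\alpha}/|\xi|)$ for all $\alpha$.

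Let $L=(2t)^{A_0}$ with $A_0$ large, and put $\chi_L=\chi(|D|/L)$. On $|\xi|\ge L$, any prescribed number of $\xi$-derivatives of $a(t,x-2t\xi,\xi)$ are bounded. Stationary phase for the quadratic phase $(x-y)\cdot\xi-t|\xi|^2$ gives
\[
\|e^{-itH}(1-\chi_L)\|_{L^1\to L^\infty}\lesssim t^{-d/2}.
\]

Put $\Omega=L^4$. The operators $(1-\chi(H/\Omega))\chi_L$ and $(1-\Pac)(1-\chi_L)$ map $L^1$ to the domain of $H^d$ with norm $O(L^{-j})$, for every $j$. For the first, use $\|H^j\chi_L\|_{L^1\to L^2}\lesssim L^{2j+d/2}$. For the second, use that $1-\Pac$ is smoothing. Therefore
\[
e^{-itH}\Pac=e^{-itH}\Pac\,\chi(H/\Omega)\chi_L+O_{L^1\to L^\infty}(t^{-d/2}).
\]
The convolution kernel of $\chi_L$ is bounded in $L^1$. Also $\max(|x|,|y'|)\ge X$ for every $y'$. So Proposition \ref{prop:main} gives the result.

\emph{The case $W\ne0$.} Now $d=3$. Take $\Omega=X^{2\kappa}$. The kernels $K_\Omega$, $K_{1,\Omega}$ and $K_1$ have already been estimated. It remains to bound
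\[
\int_0^\infty e^{-itk^2}(1-\chi(k^2/\Omega))(\cE-\cE_1)(k^2;x,y)\,2k\,dk.
\]
Here $X\le k^{1/\kappa}$, so Lemma \ref{lem:had} applies. In \eqref{eq:resid}, measure $G_k(x,\cdot)$ in $L^\infty(\mathcal B)$, and measure $W$ and $G_k(\cdot,y)$ in $L^2(\mathcal B)$. This gives
\[
(R-R_1)(k^2+i0)(x,y)=e^{i\varphi(k)}B(k),\qquad\varphi=\varphi_x+\varphi_y,\quad|\partial_k^jB|\lesssim X^{-1}.
\]
The phases to be considered are $\Phi=-tk^2\pm\varphi$. Split the integral smoothly into unit intervals.

For the minus sign, or where $tk\not\sim X$, we have $|\Phi'|\gtrsim X+tk$. These intervals are negligible in total.

In the remaining range, $|\Phi''|\sim t$ and the higher derivatives are $O(t)$. The intervals nearest the minimum of $|\Phi'|$ contribute $O(t^{-1/2}k/X)=O(t^{-3/2})$. An interval at distance $j\ge2$ from it contributes $O((tj)^{-2}k/X)$. The sum is $O(t^{-3/2})$.
\end{proof}

\subsection{Short times}
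For $W=0$ the following argument is that of \cite{JSS}. Local-in-time bounds with Coulomb singularities are due to Yajima \cite{Ya}. We include a direct proof for our class.

\begin{lemma}\label{lem:short}
For $0<|t|\le1$, $\|e^{-itH}\Pac\|_{L^1\to L^\infty}\lesssim|t|^{-d/2}$.
\end{lemma}

\begin{proof}
The operator $e^{-itH}(1-\Pac)$ is uniformly bounded from $L^1$ to $L^\infty$. So it suffices to estimate $e^{-itH}$ for $t>0$.

Since $V_1$ is a symbol of negative order, $\widehat V_1\in L^1$. A product of plane waves and free propagators of total duration $s$ has a kernel of modulus $(4\pi s)^{-d/2}$. If $W=0$, the Dyson series is therefore bounded by $Ct^{-d/2}e^{Ct\|\widehat V_1\|_1}$.

If $d=3$, split $W=\sum_{j\ge0}W_j$ dyadically according to the distance from $\mathcal S$. Then
\[
\|W_j\|_1\lesssim2^{j(\nu-3)},\qquad\|\widehat W_j\|_1\lesssim2^{j\nu}.
\]
Consider a Dyson term with factors $W_{j_1},\dots,W_{j_m}$ at times $s_1<\dots<s_m$, and any number of plane waves. Put $s_0=0$ and $s_{m+1}=t$. Its kernel is bounded by each of
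\[
C^{m+1}t^{-3/2}\prod_i\|\widehat W_{j_i}\|_1\qquad\text{and}\qquad C^{m+1}\prod_i\|W_{j_i}\|_1\prod_{i=0}^m(s_{i+1}-s_i)^{-3/2}.
\]
Take the geometric mean. The sums over the $j_i$ converge because $\nu<3/2$. Integration over the times gives $C^{m+1}t^{-3/2+m/4}/\Gamma(\frac{m+1}4)$, which is summable in $m$. The plane waves contribute the same exponential factor as before.

The bound is uniform for the partial sums of $\sum W_j$, and it passes to $H$ by strong resolvent convergence.
\end{proof}

\section{Threshold asymptotics and long-time sharpness}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
By \eqref{eq:ker} and Proposition \ref{prop:main}, the kernel $\cE(0;x,y)$ is bounded. Since $K(-t;x,y)=\overline{K(t;x,y)}$, we may assume $t\ge1$. Let $X=\max(|x|,|y|)$.

Integrate by parts in the formula for $K$, as many times as \eqref{eq:ker} requires for absolute convergence. The boundary terms at $E=0$ give
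\[
K(t;x,y)=\frac{\cE(0;x,y)}{it}+O(t^{-2}\jp X^{C_1})
\]
for some $C_1$. If $X$ is bounded, or if $X\le t^{1/(2C_1)}$, the error is $O(t^{-3/2})$.

Otherwise Propositions \ref{prop:main} and \ref{prop:far} apply with $A=2C_1$. They give
\[
|K(t;x,y)|+t^{-1}|\cE(0;x,y)|\lesssim t^{-1-\delta_0/(2C_1)}+t^{-5/4}.
\]
This proves the norm asymptotics, with $\delta=\min(\delta_0/(2C_1),1/4)$.

The kernel of $\cE(0)$ is continuous and positive semidefinite, so
\[
\|\cE(0)\|_{L^1\to L^\infty}=\sup_x\cE(0;x,x).
\]
Under the hypotheses checked in Proposition \ref{prop:res}, Fournais and Skibsted \cite[Sections 1 and 5]{FS} prove that $\cE(0)\ne0$. Hence the limit in the theorem is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Use Lemma \ref{lem:short} for $|t|\le1$ and Theorem \ref{thm:asym} for $|t|\ge1$.
\end{proof}

\end{document}
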